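# Random Assignment with General Costs: An Exact Formula and Finite-Size Corrections

Claude

*Autonomous unpublished manuscript*

**Abstract.** The expected optimum of the $n\times n$ random assignment problem is known exactly for exponential costs. For costs of pseudo-dimension $d>1$, meaning $\mathbb P(W\le x)\sim x^d$ as $x\downarrow0$, only the leading order has been proved. The finite-size corrections, first studied by Mézard and Parisi in 1987, have remained predictions of the replica method. We prove an exact formula for every $n$ and every cost matrix with independent, identically distributed, integrable rows. It expresses the expected optimum through a transport problem in which the rows are replaced by their law and the column capacities are uniform on the simplex. A local analysis of the dual of this problem gives the finite-size corrections for every $d\ge1$. For power-law and Weibull costs we obtain the coefficient of $1/n$, with error $O(n^{-3/2+\epsilon})$. For Gamma costs with $d>1$ we prove the predicted positive correction of order $n^{-1/d}$.

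## 1 Introduction

Given a random $n\times n$ cost matrix $(W_{ig})$, the assignment problem asks for
$$A_n=\min_{\sigma}\sum_{i=1}^nW_{i\sigma(i)},$$
where $\sigma$ ranges over permutations. It is a standard test of the methods of disordered systems. For independent standard exponential costs, Mézard and Parisi (1985) predicted that $\mathbb EA_n\to\pi^2/6$, and Aldous (2001) proved it. Parisi (1998) conjectured the exact value $\sum_{k\le n}k^{-2}$, which was established by Linusson and Wästlund (2004) and by Nair, Prabhakar and Sharma (2005). Both proofs depend on special properties of the exponential law.

The general model of Mézard and Parisi has independent costs with $\mathbb P(W_{ig}\le x)\sim x^d$, as for the distance between two random points of $\mathbb R^d$. They predicted that $n^{1/d-1}\mathbb EA_n$ converges to a constant $\beta_d$ determined by an integral equation. Wästlund (2012) proved the mean-field prediction for $d\ge1$, Salez (2015) solved the existence and uniqueness problem for the equation when $d>1$, and Larsson (2021) treated $0<d<1$. These results concern the limit only.

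Much more has been predicted. Mézard and Parisi (1987) computed a correction of order $1/n$ by the replica method, and Parisi and Ratiéville (2002) revised its coefficient. Caracciolo, D'Achille, Malatesta and Sicuro (2017) found that the correction is not universal. When $d>1$, passing from a power law to a Gamma law changes its order from $1/n$ to $n^{-1/d}$. To our knowledge, no finite-size correction has been proved for any $d>1$, nor has any polynomial rate of convergence.

In this paper we derive the corrections rigorously for all $d\ge1$. The first step is an exact formula for $\mathbb EA_n$ that holds for every integrable cost distribution. It replaces the piecewise linear dual of the assignment problem by its convolution with the law of one row. The remaining randomness consists of $n$ independent exponential variables in the linear term of a concave objective. The second step maximizes this objective. The limiting equation supplies an approximate maximizer, one Newton step improves it, and a local curvature bound shows that the remaining gain is negligible.

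Section 2 presents the exact formula. Section 3 introduces the limiting equation and states the expansion. Section 4 discusses what remains open. All proofs are in the appendices.

**Notation.** We write $x_+=\max(x,0)$ and $\mathcal S=\{u\in[0,\infty)^n:\sum_gu_g=1\}$. Positive constants $c,C$ do not depend on $n$ and may change from line to line. An event holds *with overwhelming probability* if its complement has probability $O(n^{-N})$ for every $N$. We write $\xi\prec\delta_n$, or $\xi=O_\prec(\delta_n)$, if $|\xi|\le n^\epsilon\delta_n$ with overwhelming probability for every $\epsilon>0$. When $\xi$ depends on parameters, the bound refers to its supremum over the stated range.

## 2 An exact formula and the smoothed dual problem

### 2.1 Independent rows

Suppose that the rows of $(W_{ig})$ are independent and identically distributed. Entries within a row may be dependent. For $y\in\mathbb R^n$ and $u\in\mathcal S$, define
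$$\Phi(y)=\mathbb E\min_{g}(W_{1g}-y_g),\qquad T(u)=\sup_{y\in\mathbb R^n}\{\Phi(y)+\langle u,y\rangle\}.\tag{2.1}$$
By duality, $T(u)$ is the least expected cost of choosing one column from a single random row, subject to choosing column $g$ with probability $u_g$. Up to signs, it is the generalized entropy of discrete choice theory (Galichon and Salanié, 2022).

**Theorem 2.1.** *Let the rows be independent and identically distributed with integrable entries, and let $D$ be uniformly distributed on $\mathcal S$. Then, for every $n$,*
$$\mathbb EA_n=n\,\mathbb E\,T(D).\tag{2.2}$$

The theorem covers, for example, the matching of independent random points to $n$ fixed sites under any integrable cost.

**Remark 2.1.** The proof writes $A_n$ as a mixed volume and averages over the rows. Vitale (1991) averaged in this way to compute expected absolute determinants. The link between matchings and volumes of sums of simplices appears in Postnikov (2009). The mixed volume we need is the one that Bernstein's (1975) theorem associates with the degree of a generic polynomial determinant, and we compute it directly. For uniform costs, Mordant (2026) used a different exact passage to dual variables to prove a central limit theorem.

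### 2.2 Independent entries

If all entries are independent with a continuous distribution function $F$, then
$$\Phi(y)=\int_{\mathbb R}\Big[\prod_{g=1}^n\{1-F(t+y_g)\}-\mathbf 1(t<0)\Big]\,dt.\tag{2.3}$$
This function is concave. Since ties have probability zero, it is also continuously differentiable, with $\partial_g\Phi(y)=-\pi_g(y)$. Here $\pi_g(y)$ is the probability that column $g$ attains the minimum in (2.1). These properties make (2.2) suitable for asymptotic analysis.

## 3 Asymptotic theory

### 3.1 The limiting equation and its linearization

Fix $d\ge1$, and put $\Lambda(x)=x_+^d$ and $a(x)=dx^{d-1}\mathbf 1(x>0)$. The Mézard–Parisi equation for $\theta:\mathbb R\to[0,1]$ is
$$\theta(t)=e^{-G(t)},\qquad G(t)=\int_{\mathbb R}a(t+y)\theta(y)\,dy.\tag{3.1}$$
Salez (2015) proved that it has a unique solution for every $d>1$. For $d=1$ we take the solution $\theta(t)=1/(1+e^t)$. We use only existence.

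The function $\theta$ is a continuous survival function (Lemma B.1). Let $X,Y,Z$ be independent with $\mathbb P(X>t)=\mathbb P(Y>t)=\mathbb P(Z>t)=\theta(t)$. Their density is $m=G'\theta$. Moreover,
$$G(t)=\mathbb E\Lambda(t+Y),\qquad G'(t)=\mathbb Ea(t+Y),$$
and $G(Y)$ is standard exponential. Define a Markov operator $Q$ and a finite measure $\mu$ by
$$Qf(y)=\frac{\mathbb E\{a(y+X)f(X)\}}{G'(y)},\qquad \mu(dy)=G'(y)m(y)\,dy.$$
The total mass of $\mu$ is $\alpha=\mathbb Ea(X+Y)$. Let $\|\cdot\|$ be the norm of $L^2(\mu)$, and let $\Pi$ be the orthogonal projection onto the complement of the constants.

**Proposition 3.1.** *The operator $Q$ is self-adjoint on $L^2(\mu)$, and $Q\Pi$ has norm less than one. Hence*
$$\mathcal R(f)=\sum_{j\ge0}\|Q^j\Pi f\|^2$$
*is a bounded quadratic form on $L^2(\mu)$.*

The constants in the expansion are
$$\tau_\kappa=\frac{\mathbb E(X+Y)_+^{d+\kappa+1}}{d+\kappa+1}\quad(\kappa\ge0),\qquad \beta_d=d\,\tau_0,$$
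$$\gamma_d=-\frac1{2\alpha}+\frac12\,\mathbb E\,\mathcal R\Big(\frac{\Lambda(\cdot+Z)}{G'}\Big)-\mathcal R\Big(\frac G{G'}\Big).\tag{3.2}$$
They are finite because $\mathbb E\|\Lambda(\cdot+Z)/G'\|^2=\tau_d$ and $\|G/G'\|^2=\int G^2\theta$.

### 3.2 Finite-size corrections

We impose two conditions on the costs.

**(A1)** The entries are independent and nonnegative, with a common continuous distribution function $F$ and finite mean.

**(A2)** The function $H=-\log(1-F)$ is absolutely continuous near zero. For some $d\ge1$, $b\in\mathbb R$ and $\kappa'>\kappa>0$,
$$H'(x)=dx^{d-1}+b(d+\kappa)x^{d+\kappa-1}+O(x^{d+\kappa'-1})\qquad(x\downarrow0).$$

The leading coefficient in (A2) only fixes the unit of cost.

**Theorem 3.1.** *Under (A1) and (A2), for every $\epsilon>0$,*
$$n^{1/d-1}\,\mathbb EA_n=\beta_d+\frac{\gamma_d}{n}-b\,\tau_\kappa\,n^{-\kappa/d}+O(n^\epsilon\delta_n),$$
*where $\delta_n=n^{-3/2}+n^{-1/2-\kappa/d}+n^{-2\kappa/d}+n^{-\kappa'/d}$.*

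Since $\delta_n$ is polynomially smaller than $n^{-1}+n^{-\kappa/d}$, the theorem determines the first correction for the standard families.

**Corollary 3.1.** *Let $\epsilon>0$.*

*(i) For $F(x)=1-e^{-x^d}$ with $d\ge1$,*
$$n^{1/d-1}\mathbb EA_n=\beta_d+\gamma_d/n+O(n^{-3/2+\epsilon}).$$

*(ii) For $F(x)=x^d$ on $[0,1]$ with $d\ge1$,*
$$n^{1/d-1}\mathbb EA_n=\beta_d+(\gamma_d-\tau_d/2)/n+O(n^{-3/2+\epsilon}).$$

*(iii) For the Gamma density $dx^{d-1}e^{-\lambda x}$ with $d>1$ and $\lambda=\Gamma(d+1)^{1/d}$,*
$$n^{1/d-1}\mathbb EA_n=\beta_d+\frac{\lambda d\,\tau_1}{d+1}\,n^{-1/d}+O\big(n^{-\min(1,2/d)+\epsilon}\big).$$

These follow by taking $(b,\kappa,\kappa')$ equal to $(0,d,2d)$, $(1/2,d,2d)$ and $(-\lambda d/(d+1),1,\min(2,d))$, respectively.

**Remark 3.1 (The case $d=1$).** Comparing (i) with Parisi's formula gives $\gamma_1=-1$. Since $\alpha=1/2$ here, this is the first term of (3.2). For logistic variables, $\mathbb P(X+Y>x)=-\{x/(e^x-1)\}'$, so $\tau_1=4\zeta(3)$. Part (ii) then gives, for uniform costs,
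$$\mathbb EA_n=\frac{\pi^2}6-\frac{1+2\zeta(3)}n+O(n^{-3/2+\epsilon}),$$
in agreement with Parisi and Ratiéville (2002).

**Remark 3.2 (Method).** The proof establishes curvature of the smoothed objective only in a small box, and then uses concavity to place the global maximizer inside that box. This form of localization is familiar for convolution-smoothed losses in statistics; see Tan, Wang and Zhou (2022). Here the capacities $D_g$ have very different sizes, so we obtain the curvature from a maximum principle.

## 4 Discussion

Theorem 2.1 reduces the mean of the random assignment problem to a smooth problem with $n$ random inputs. Theorem 3.1 uses it to prove the predicted form of the finite-size corrections for every $d\ge1$, with explicit coefficients. It also gives a proof of the limit $\beta_d$ that does not use local weak convergence.

Three questions remain. First, for $d>1$ we have not reduced (3.2) to the expressions in the replica literature, and we do not claim that they coincide. Second, Theorem 2.1 holds for $0<d<1$, but our expansion uses the monotonicity of $a$ and does not cover that range. Third, the exact formula is specific to bipartite matching, so the complete graph needs a different argument.

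## Appendix A: Proof of Theorem 2.1

The case $n=1$ is immediate, so let $n\ge2$. We use standard facts about the mixed volume $V$ of compact convex sets in $\mathbb R^n$ (Schneider, 2014, Chapter 5). It is symmetric, monotone under inclusion, and multilinear under nonnegative Minkowski combinations. It satisfies
$$\operatorname{Vol}\Big(\sum_i\lambda_iK_i\Big)=\sum_{i_1,\dots,i_n}\lambda_{i_1}\cdots\lambda_{i_n}V(K_{i_1},\dots,K_{i_n})\qquad(\lambda_i\ge0).\tag{A.1}$$

Call the last coordinate vertical, and let $U$ be the vertical unit segment starting at the origin. A mixed volume containing $U$ twice is zero. The value of $nV(U,K,\dots,K)$ is the $(n-1)$-dimensional volume of the horizontal projection of $K$. For a horizontal set $S$, the value of $nV(K,S,\dots,S)$ is the height of $K$ times the $(n-1)$-dimensional volume of $S$.

Identify $\mathcal S$ with a simplex in $\mathbb R^{n-1}$ by dropping one coordinate. Its volume is $1/(n-1)!$. For $z\in[0,\infty)^n$, put
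$$K(z)=\{(u,t):u\in\mathcal S,\ 0\le t\le\langle z,u\rangle\}.$$
If $\lambda_i\ge0$ and $\sum_i\lambda_i=1$, then $\sum_i\lambda_iK(z_i)$ is the region between zero and the graph of
$$R(u)=\max\Big\{\sum_i\lambda_i\langle z_i,q_i\rangle:\ q_i\in\mathcal S,\ \sum_i\lambda_iq_i=u\Big\}.\tag{A.2}$$

**Step 1: The mixed volume.** We claim that
$$n!\,V(K(z_1),\dots,K(z_n))=M:=\max_\sigma\sum_iz_{i\sigma(i)}.\tag{A.3}$$

By duality for bipartite matching, there are $p_i,y_g\ge0$ with $z_{ig}\le p_i+y_g$ and $\sum_ip_i+\sum_gy_g=M$. Then $K(z_i)\subseteq K(y)+p_iU$. The mixed volume is therefore at most
$$\operatorname{Vol}K(y)+\sum_ip_i\,V(U,K(y),\dots,K(y))=\frac{\sum_gy_g+\sum_ip_i}{n!}=\frac M{n!}.$$

For the reverse inequality, relabel the columns so that the identity permutation is optimal. Put $c_i=z_{ii}$, so that $K(z_i)\supseteq K(c_ie_i)$. For the vectors $c_ie_i$, the function (A.2) equals $\sum_ic_i\min(\lambda_i,u_i)$, which is linear in $(c_1,\dots,c_n)$. By (A.1), their mixed volume is also linear in $(c_1,\dots,c_n)$. It thus equals
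$$\sum_ic_i\,V(K(e_i),K(0),\dots,K(0))=\frac M{n!}.$$
This proves (A.3).

**Step 2: Averaging.** Suppose that two row laws can be coupled with $\mathbb E\max_g|W_{1g}-W'_{1g}|\le\epsilon$. Then each side of (2.2) differs by at most $n\epsilon$ between the two laws. It therefore suffices to treat finitely supported laws.

Write the atoms as $w\mathbf 1-z_i$, with $w\in\mathbb R$ and $z_i\ge0$, and let their masses be $\lambda_i$. Linear programming duality gives $T=w-R$, with $R$ as in (A.2). The left side of (A.1), applied to the sets $K(z_i)$, is $\mathbb ER(D)/(n-1)!$. By (A.3), the right side is $(nw-\mathbb EA_n)/n!$. Equating them proves (2.2). ∎

## Appendix B: Proofs of Results in Section 3

We begin with two lemmas, which are proved in Appendix C.

**Lemma B.1.** *The function $\theta$ is a positive continuous survival function, and $G$ is convex and strictly increasing. In addition:*

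*(a) We have $m(t)\le Ce^{-c|t|}$ for all $t$, and $\theta(t)+G(-t)\le Ce^{-ct}$ for $t\ge0$.*

*(b) For $y\ge0$, we have $G(y)\le C(1+y)^d$ and $c(1+y)^{d-1}\le G'(y)\le C(1+y)^{d-1}$. For all $t$, we have $0\le G''(t)\le C(1+|t|)^d$.*

*(c) For each $j\ge0$ there is $C_j$ such that, for all $y$,*
$$\int a(t+y)\theta(t)(1+|t|)^j\,dt\le C_j(1+|y|)^{C_j}G'(y).$$

Define
$$\varphi_z(t)=\Lambda(t+z)-G(t)-\{G(z)-1\},\qquad r_z(y)=\int a(t+y)\theta(t)\varphi_z(t)\,dt,\qquad v_z=r_z/G'.$$

**Lemma B.2.** *We have $\int v_z\,d\mu=0$. The series $h_z=\sum_{j\ge0}Q^{2j}v_z$ converges, and*
$$G'(h_z-Q^2h_z)=r_z,\qquad |h_z(y)|+|r_z(y)|\le C(1+|z|)^d(1+|y|)^C.$$
*Moreover, $\mathbb Eh_Z(y)=\mathbb Er_Z(y)=0$ for every $y$.*

### B.1 Proof of Proposition 3.1

The measure $\mu(dy)Q(y,dt)=a(t+y)m(t)m(y)\,dt\,dy$ is symmetric, so $Q$ is self-adjoint.

For $y\ge0$, Lemma B.1(b) gives $Q(y,dt)\ge c\,\mathbf 1(t\ge1)m(t)\,dt$. For $y<0$, the measure $Q(y,\cdot)$ is supported on $(0,\infty)$. Hence $Q^2(y,dt)\ge c\,\mathbf 1(t\ge1)m(t)\,dt$ for all $y$. By Doeblin's argument, there is $q<1$ such that
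$$\|Q^{2j}\Pi f\|_\infty\le2q^j\|f\|_\infty\tag{B.1}$$
for bounded $f$. Bounded functions are dense in $L^2(\mu)$, so the spectral theorem gives $\|Q\Pi\|^2\le q$. ∎

### B.2 Proof of Theorem 3.1

Multiply all costs by $n^{1/d}$. A rescaled cost has survival function $\exp\{-\Lambda_n(x)/n\}$, where $\Lambda_n(x)=nH(n^{-1/d}x)$. From now on, $\Phi$, $T$ and $\pi_g$ refer to the rescaled costs. Put
$$\rho=n^{-\kappa/d},\qquad \eta=n^{-1}+\rho,\qquad \ell=\log^2n,\qquad L=\ell^2.$$
By (A2), uniformly for $x\le2L$,
$$\Lambda_n'(x)=a(x)\{1+O_\prec(\rho)\},\qquad \Lambda_n(x)=\Lambda(x)+b\rho\,x_+^{d+\kappa}+O_\prec(n^{-\kappa'/d}).\tag{B.2}$$

Let $Y_1,\dots,Y_n$ be independent copies of $Y$. Put $\bar G=n^{-1}\sum_gG(Y_g)$ and $D_g=G(Y_g)/(n\bar G)$. The variables $G(Y_g)$ are standard exponential. Thus $D$ is uniform on $\mathcal S$ and independent of $\bar G$, which has mean one. Theorem 2.1 gives
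$$n^{1/d-1}\mathbb EA_n=\mathbb E\sup_yJ(y),\qquad J(y)=\bar G\,\Phi(y)+\frac1n\sum_gG(Y_g)y_g.\tag{B.3}$$
The function $J$ is concave, is invariant under adding a constant to all coordinates, and satisfies $\partial_gJ=\bar G(D_g-\pi_g)$. Probabilities defining $\pi_g$ are taken over a cost row, with the $Y_k$ held fixed.

Define
$$\Delta(t)=\frac1n\sum_k\Lambda(t+Y_k)-G(t),\qquad r=\frac1n\sum_kr_{Y_k},\qquad h=\frac1n\sum_kh_{Y_k}.$$
Then
$$r(y)=\int a(t+y)\theta(t)\{\Delta(t)-(\bar G-1)\}\,dt.\tag{B.4}$$
The next lemma is also proved in Appendix C.

**Lemma B.3.** *Uniformly for $|t|\le2L$ and $1\le g\le n$, each of*
$$\bar G-1,\quad \Delta(t),\quad h(Y_g),\quad \frac1n\sum_ka(t+Y_k)-G'(t),\quad \frac1n\sum_k(t+Y_k)_+^{d+\kappa}-\mathbb E(t+Y)_+^{d+\kappa}$$
*is $O_\prec(n^{-1/2})$. Furthermore,*
$$\frac1n\sum_ka(t+Y_k)h(Y_k)=G'(t)Qh(t)+O_\prec(n^{-1}).\tag{B.5}$$

In particular, both sides of (B.5) are $O_\prec(n^{-1/2})$. Let $B=\{k:Y_k\ge3\}$ and $c_0=\theta(3)/2$. We work on the event
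$$\max_g|Y_g|\le\ell,\quad \min_gG(Y_g)\ge e^{-\ell},\quad |B|\ge c_0n,\quad \max_g|h(Y_g)|\le1,\quad \tfrac12\le\bar G\le2,\tag{B.6}$$
which has overwhelming probability. Let $y^s$ be the vector with coordinates $Y_g+sh(Y_g)$, for $0\le s\le1$.

**Step 1: The gradient along the Newton step.** We show that, uniformly in $s$ and $g$,
$$n\,\partial_gJ(y^s)=(1-s)\,r(Y_g)+G(Y_g)\,O_\prec(\eta).\tag{B.7}$$

At $y^s$, the minimum in (2.1) exceeds $L-1$ with probability at most $\exp\{-c_0\Lambda_n(L-1)\}\le e^{-cL}$, because of the columns in $B$. Since $G(Y_g)\ge e^{-\ell}$, an error of order $n^Ce^{-cL}$ is absorbed in (B.7). Up to such an error, a shift of the integration variable gives
$$n\pi_g(y^s)=\int_{-L}^L\Lambda_n'(t+Y_g)\exp\Big\{-\frac1n\sum_k\Lambda_n(t+Y_k+e_k)\Big\}\,dt,\tag{B.8}$$
where $e_k=s\{h(Y_k)-h(Y_g)\}$.

With overwhelming probability, $\max_k|e_k|\le\bar e:=n^{-1/2+\epsilon}$. By convexity,
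$$|\Lambda(x+e_k)-\Lambda(x)-a(x)e_k|\le\bar e\,\{a(x+\bar e)-a(x-\bar e)\}.$$
Average this over $x=t+Y_k$. By Lemma B.3 and the bound on $G''$, the average is $O_\prec(\bar e^{\,2})$. As $\epsilon$ is arbitrary, (B.2) and (B.5) give
$$\frac1n\sum_k\Lambda_n(t+Y_k+e_k)=G(t)+\Delta(t)+sG'(t)\{Qh(t)-h(Y_g)\}+O_\prec(\eta).$$
The second and third terms on the right are $O_\prec(n^{-1/2})$. Therefore $\bar G$ times the integrand of (B.8) equals
$$a(t+Y_g)\theta(t)\Big[1+(\bar G-1)-\Delta(t)-sG'(t)\{Qh(t)-h(Y_g)\}+O_\prec(\eta)\Big].\tag{B.9}$$

The explicit terms in (B.9) vanish for $t<-L$. Their integral over $t>L$ is $O(n^Ce^{-cL})$, by Lemmas B.1 and B.2. We may thus integrate them over $\mathbb R$. Using (3.1), (B.4) and $\theta G'=m$, we obtain
$$n\bar G\pi_g(y^s)=G(Y_g)-r(Y_g)+sG'(Y_g)(h-Q^2h)(Y_g)+G(Y_g)O_\prec(\eta).$$
Lemma B.2 now yields (B.7).

Integrating (B.7) along the segment from $y^0$ to $y^1$ gives
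$$J(y^1)-J(y^0)=\frac1{2n}\sum_gr(Y_g)h(Y_g)+O_\prec(n^{-1/2}\eta).\tag{B.10}$$

We record one more consequence of (B.9). Let $\pi_g^+$ be the probability that, at $y^1$, column $g$ attains the minimum and that minimum lies in $[0,L]$. With overwhelming probability, for all $g$,
$$n\pi_g^+\ge c\int_1^{L-1}a(t+Y_g)\theta(t)\,dt\ge\frac{c\,G(Y_g)}\ell.\tag{B.11}$$
To check the last inequality when $Y_g\le-1$, note that the integral is $G(Y_g)-O(e^{-cL})$. When $Y_g>-1$, integrate over $[2,3]$ and use $G(Y_g)\le C(2+Y_g)^d$. Hence $\pi_g^+\ge cD_g/\ell$.

**Step 2: Localization.** We show that
$$0\le\sup_yJ(y)-J(y^1)\prec\eta^2.\tag{B.12}$$
Write $y=y^1$. By (B.7), $|\pi_g(y)-D_g|\le\eta'D_g$ for all $g$, where $\eta'\prec\eta$.

Let $w$ maximize $J(y+w)$ over $[0,1]^n$. Let $g$ and $g'$ index its largest and smallest coordinates, and put $\omega=w_g-w_{g'}$. Suppose that $\omega>0$. Then $w_g>0$ and $w_{g'}<1$, so optimality implies
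$$\pi_g(y+w)\le D_g,\qquad \pi_{g'}(y+w)\ge D_{g'}.\tag{B.13}$$

Condition on the rescaled cost in column $g$, and call its value $t+y_g$. At $y+w$, this column attains the minimum with conditional probability
$$\prod_{k\ne g}\exp\{-\Lambda_n(t+y_k+w_k-w_g)/n\}.$$
For every $t$, this is at least its value at $w=0$. For $k\in B$ we have $y_k\ge2$, and $\Lambda_n'\ge1/2$ on $[1,2L]$. So for $0\le t\le L$ the product increases by a factor of at least $1+(2n)^{-1}\sum_{k\in B}(w_g-w_k)$. It follows that
$$\pi_g(y+w)-\pi_g(y)\ge\frac{\pi_g^+}{2n}\sum_{k\in B}(w_g-w_k).$$
The same argument for $g'$, using $e^{-x}\le1-x/2$ on $[0,1]$, gives
$$\pi_{g'}(y)-\pi_{g'}(y+w)\ge\frac{\pi_{g'}^+}{4n}\sum_{k\in B}(w_k-w_{g'}).$$

By (B.13), the two left sides are at most $\eta'D_g$ and $\eta'D_{g'}$. Divide by $D_g$ and $D_{g'}$, apply (B.11), and add. This gives $\omega\le C\ell\eta'$, which also holds trivially when $\omega=0$.

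In particular, $\omega<1$ with overwhelming probability. Adding a constant to all coordinates then moves $w$ into the open cube without changing $J$. By concavity, $y+w$ is a global maximizer. Since $\sum_k\partial_kJ=0$, concavity also gives
$$J(y+w)-J(y)\le\omega\sum_k|\partial_kJ(y)|\le\omega\,\bar G\,\eta'.$$
This proves (B.12).

**Step 3: The value at the starting point.** Use (2.3) at $y^0$. The integrand vanishes for $t<-L$. For $t>L$, retain one factor from $B$ for integrability and bound the other factors from $B$ by their values at $L$. The finite mean in (A1) then bounds this part of the integral by $Cn^{1/d}e^{-cL}$.

On $[-L,L]$, (B.2) and Lemma B.3 show that the product in (2.3) equals
$$\theta(t)\Big\{1-\Delta(t)+\tfrac12\Delta(t)^2-b\rho\,\mathbb E(t+Y)_+^{d+\kappa}+O_\prec(\delta_n)\Big\}.$$
We have $\int\{\theta(t)-\mathbf 1(t<0)\}\,dt=\mathbb EX$ and $\int\theta(t)\,\mathbb E(t+Y)_+^{d+\kappa}\,dt=\tau_\kappa$. The tails of the explicit integrals beyond $[-L,L]$ are negligible by Lemma B.1. Combining this with (B.10) and (B.12) gives $\sup_yJ(y)=M_n+O_\prec(\delta_n)$, where
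$$
\begin{aligned}
M_n={}&\bar G\,\mathbb EX+\frac1n\sum_gY_gG(Y_g)-\bar G\int\theta\Delta+\frac12\int\theta\Delta^2\\
&+\frac1{2n}\sum_gr(Y_g)h(Y_g)-b\rho\tau_\kappa .
\end{aligned}
$$

The second moment of $M_n$ is bounded. Also $0\le\sup_yJ(y)=\bar G\,T(D)\le\bar G\,n^{1/d}\mathbb EW_{11}$, where $W_{11}$ is an unscaled cost. The exceptional events are therefore negligible in expectation, and (B.3) becomes
$$n^{1/d-1}\mathbb EA_n=\mathbb EM_n+O(n^\epsilon\delta_n).\tag{B.14}$$

**Step 4: The coefficients.** Since $(G\theta)'=(1-G)m$, integration by parts gives
$$\operatorname{Cov}\{G(Y),f(Y)\}=\int G\theta f'\tag{B.15}$$
for locally Lipschitz $f$ with polynomially bounded derivative.

Taking $f(y)=y$ gives $\mathbb E\{YG(Y)\}-\mathbb EX=\int G\theta=\tau_0$. By symmetry, $2\mathbb E\{YG(Y)\}=\mathbb E(X+Y)_+^{d+1}=(d+1)\tau_0$. Thus the first two terms of $M_n$ have total mean $d\tau_0=\beta_d$.

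Put $I=\int G^2\theta$. The function $f(y)=\int\Lambda(t+y)\theta(t)\,dt$ has derivative $G$. Hence (B.15) and a variance calculation give
$$\mathbb E\Big(\bar G\int\theta\Delta\Big)=\frac In,\qquad \mathbb E\int\theta\Delta^2=\frac{\tau_d-I}n.$$
Next expand $r(Y_g)h(Y_g)=n^{-2}\sum_{j,k}r_{Y_j}(Y_g)h_{Y_k}(Y_g)$. By the centering in Lemma B.2, only terms with $j=k$ have nonzero mean. Therefore
$$\mathbb E\{r(Y_g)h(Y_g)\}=\frac1n\,\mathbb E\{r_Z(Y)h_Z(Y)\}+O(n^{-2})=\frac1n\,\mathbb E\mathcal R(v_Z)+O(n^{-2}).$$
Apart from the term $-b\rho\tau_\kappa$, the coefficient of $1/n$ in $\mathbb EM_n$ is thus
$$\tfrac12\{\tau_d-3I+\mathbb E\mathcal R(v_Z)\}.\tag{B.16}$$

It remains to identify (B.16) with (3.2). Put $u_z=\Lambda(\cdot+z)/G'$ and $\bar u=\mathbb Eu_Z=G/G'$. The definitions give
$$v_z=Q(u_z-\bar u)-\{G(z)-1\}\bar u.$$
By (B.15), $\mathbb E[\{G(Z)-1\}u_Z]=Q\bar u$. Using self-adjointness and $\operatorname{Var}G(Z)=1$, we obtain
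$$\mathbb E\mathcal R(v_Z)=\mathbb E\mathcal R(Qu_Z)-3\mathcal R(Q\bar u)+\mathcal R(\bar u).$$
Now $\mathcal R(Qf)=\mathcal R(f)-\|\Pi f\|^2$. Since $\int u_z\,d\mu=G(z)$ and $\mathbb EG(Z)^2=2$,
$$\mathbb E\|\Pi u_Z\|^2=\tau_d-2/\alpha,\qquad \|\Pi\bar u\|^2=I-1/\alpha.$$
Consequently,
$$\mathbb E\mathcal R(v_Z)=\mathbb E\mathcal R(u_Z)-2\mathcal R(\bar u)-\tau_d+3I-1/\alpha.$$
So (B.16) equals $\gamma_d$, and (B.14) proves the theorem. ∎

## Appendix C: Proofs of Auxiliary Lemmas

### C.1 Proof of Lemma B.1

Since $a$ is nondecreasing, so is $G$. If $G(t_0)=\infty$, then $\theta$ vanishes on $[t_0,\infty)$, and (3.1) makes $G$ finite everywhere, a contradiction. Thus $G$ is finite and $\theta>0$. Dominated convergence shows that $G$ is continuous and $G(-\infty)=0$. For $t\ge0$, we have $G(t)\ge\theta(0)t^d$. Hence $\theta$ is a continuous survival function with an exponentially bounded right tail.

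Fubini's theorem gives $G(t)=\mathbb E\Lambda(t+Y)$. So $G$ is convex, with $G'(t)=\mathbb Ea(t+Y)>0$. These two formulas show that $G(-t)$ and $G'(-t)$ decay exponentially as $t\to\infty$, and they give the upper bounds on $G$ and $G'$ in (b). Part (a) follows from $m=G'\theta$.

The lower bound in (b) follows from $G'(y)\ge\theta(1)a(1+y)$. For $d>1$, we have $G''(t)=\int a'(t+y)m(y)\,dy$, with $a'$ locally integrable. For $d=1$, we have $G''(t)=m(-t)$. Part (a) gives the stated bound in both cases.

For (c) with $y\ge0$, the integral is at most $C(1+y)^{d+j}$, while $G'(y)\ge G'(0)$. Now let $y=-s<0$. Convexity gives $\theta(s+u)\le\theta(s)e^{-G'(0)u}$ for $u\ge0$, so the integral is at most $C\theta(s)(1+s)^j$. On the other hand,
$$G'(-s)=\int_0^\infty a(u)m(s+u)\,du\ge G'(0)\theta(s)\int_0^1a(u)e^{-G'(s+1)u}\,du\ge c\,\theta(s)(1+s)^{-d(d-1)}.$$
This proves (c). ∎

### C.2 Proof of Lemma B.2

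Fubini's theorem gives $\int v_z\,d\mu=\mathbb Er_z(Y)=\mathbb E\varphi_z(X)=0$. Also $|\varphi_z(t)|\le C(1+|z|)^d(1+|t|)^d$. By Lemma B.1(b,c), both $|v_z(y)|$ and $|r_z(y)|$ are at most $C(1+|z|)^d(1+|y|)^C$.

Let $f$ be polynomially bounded. Lemma B.1(b,c) shows that $Qf$ is polynomially bounded. For $y\ge0$, we have $Q(y,dt)\le C(1+|t|)^{d-1}m(t)\,dt$, so both $Qf$ and $Q^2f$ are bounded on $[0,\infty)$. For $y<0$, the measure $Q(y,\cdot)$ is supported on $(0,\infty)$, so $Q^2f$ is bounded on $(-\infty,0)$ as well.

Applying this to $(1+|y|)^C$ gives $\|Q^2v_z\|_\infty\le C(1+|z|)^d$. By (B.1), the terms with $j\ge1$ in the series for $h_z$ decay geometrically in the supremum norm. This proves convergence, the bound on $h_z$, and the identity $h_z-Q^2h_z=v_z$. The centering follows from $\mathbb E\varphi_Z(t)=0$ and Fubini's theorem. ∎

### C.3 Proof of Lemma B.3

Let $q\ge2$. For centered $f$, the Marcinkiewicz–Zygmund inequality gives
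$$\Big\|\frac1n\sum_kf(Y_k)\Big\|_q\le C_qn^{-1/2}\|f(Y)\|_q.$$
For a kernel $\psi$ centered in each argument, two applications of Burkholder's inequality give
$$\Big\|\frac1{n^2}\sum_{j,k}\psi(Y_j,Y_k)\Big\|_q\le\frac{C_q}n\{\|\psi(Y_1,Y_2)\|_q+\|\psi(Y_1,Y_1)\|_q\}.$$

The first inequality proves the $n^{-1/2}$ bounds for fixed $t$ and $g$. For $h(Y_g)$, condition on $Y_g$ and separate the term $k=g$. For (B.5), apply the second inequality to
$$\psi(z,y)=a(t+y)h_z(y)-G'(t)Qh_z(t),$$
which is centered in each argument. For $|t|\le2L$, all the moments involved are bounded by powers of $L$. Markov's inequality with large $q$ makes these bounds simultaneous over $g$ and over a grid in $t$ of mesh $n^{-2}$.

The $n^{-1/2}$ bounds extend to all $t$ because the empirical averages are monotone in $t$, and their means are Lipschitz with constant at most $CL^C$. Between consecutive grid points, the left side of (B.5) changes by at most
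$$\max_k|h(Y_k)|\cdot\frac1n\sum_k\{a(t+n^{-2}+Y_k)-a(t+Y_k)\}\prec n^{-1}.$$
The function $G'(t)Qh(t)=\int a(t+y)h(y)m(y)\,dy$ changes by $O_\prec(n^{-2})$. Indeed, $|h(y)|m(y)\le C\ell^de^{-c|y|}$ whenever $\max_k|Y_k|\le\ell$. This proves (B.5) uniformly in $t$. ∎
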